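\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand\cA{{\cal A}}
\newcommand\cD{{\cal D}}
\newcommand\cF{{\cal F}}
\newcommand\cN{{\cal N}}
\newcommand\cO{{\cal O}}
\newcommand\cP{{\cal P}}
\newcommand\cR{{\cal R}}
\newcommand\cV{{\cal V}}
\newcommand\bbr{{\mathbb R}}
\newcommand\E{{\bf E}}
\newcommand\one{{\bf 1}}
\newcommand\ve{\varepsilon}
\newcommand\wh{\widehat}
\newcommand\wt{\widetilde}
\newcommand\ov{\overline}
\newcommand\HS{{\rm HS}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pen}{pen}

\begin{document}
\title{Adaptive asymptotically efficient estimation\\ of the conductivity in Darcy's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
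\maketitle

\begin{abstract}
We estimate the coefficient $f$ of the equation $\dv(f\nabla u)=g$ in dimension $d\ge2$ from noisy values of $u$. We find the exact asymptotic minimax quadratic risk, i.e.\ the Pinsker constant, on Sobolev neighbourhoods of every conductivity whose potential has nondegenerate critical points. These conductivities form an open dense set. One procedure attains the constant without knowing the centre of the neighbourhood, its radius, the smoothness or the noise variance.
\end{abstract}

\section{Introduction}

We study the recovery of a positive function $f$ in the regression model
\begin{equation}\label{model}
Y_i=u_f(x_i)+\sigma(x_i)\,\xi_i\,,\qquad 1\le i\le n\,,
\end{equation}
where the potential $u_f$ solves
\begin{equation}\label{pde}
\dv(f\nabla u_f)=g\quad\mbox{in }\cO\,,\qquad u_f=0\quad\mbox{on }\partial\cO\,.
\end{equation}
Here $\cO\subset\bbr^d$, $d\ge2$, is a bounded smooth domain and $g\in C^\infty(\ov\cO)$ is a known positive source. The points $x_i$ are independent and uniform in $\cO$, the errors $\xi_i$ are centred with unit variance, and the scale $\sigma$ is unknown.

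This is Darcy's problem. It comes from groundwater modelling and is a standard test case for nonlinear statistical inverse problems (see Stuart, 2010; Nickl, 2023). Convergence rates were obtained by Nickl, van de Geer, Wang, 2020, for penalized least squares, by Giordano, Nickl, 2020, for Bayes methods, and by Wang, 2026, for adaptive plug-in methods. For $f$ of Sobolev smoothness $\alpha$, the best bound for the quadratic risk in these papers is of order $n^{-2(\alpha-1)/(2\alpha+2+d)}$. Rei\ss\ and Wang found the minimax rate, up to logarithmic factors, on H\"older--Zygmund neighbourhoods of the constant conductivity on the ball. We quote their result from Liu, Chang, Hu, 2026, who study minimax rates for linear functionals.

Rates do not tell us which estimators are efficient. The semiparametric theory does not tell us either, because the efficient information vanishes for many smooth functionals of $f$ (Nickl, Paternain, 2022). For the quadratic risk, efficiency means attaining the exact minimax constant. Such constants go back to Pinsker, 1980, and Nussbaum, 1985; see Golubev, 1991, for their local form. For linear inverse problems they are known when the operator and the smoothness class are diagonal in the same basis (see Cavalier, Tsybakov, 2002). We know of no result of this kind for Darcy's problem.

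Our aim is to find this constant and to attain it. We prove that, near a conductivity $f_0$ whose potential is a Morse function, the minimax risk is asymptotically
$$
\gamma_\alpha(f_0,r)\,\big(|\cO|/n\big)^{2\alpha/(2\alpha+d+3)}\,,
$$
where $r$ is the squared Sobolev radius and $\gamma_\alpha$ is given in \eqref{gamma}.

The method comes from Galtchouk, Pergamenshchikov, 2008, who found the Pinsker constant for a direct regression in which the noise level depends on the unknown function. Their upper bound lets an oracle inequality choose among Pinsker-type weights, so that this dependence need not be known. Their lower bound applies the van Trees inequality to localized trigonometric waves with a Gaussian prior. We use both steps, since inverting \eqref{pde} also produces a noise whose law depends on $f$.

The new difficulty is the structure of this noise. The linearization of $f\mapsto u_f$ gains one derivative, except on waves whose crests follow the flow lines of $\nabla u_f$, where it gains two. These waves carry the whole risk. The amplitude of such a wave is a function on a flow line, and the noise covariance and the Sobolev norm act on it as operators that do not commute. The weights must therefore be operators acting along flow lines, which are themselves unknown.

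Section~\ref{Ad} describes the procedure, Section~\ref{Co} lists the conditions and Section~\ref{Ma} states the results. Sections~\ref{Up} and~\ref{Lo} give the main steps of the upper and lower bounds. Section~\ref{Gl} treats a fixed Sobolev ball, and Section~\ref{Cn} discusses the scope of the results. The longer proofs are in Section~\ref{Pr} and the analytic lemmas are in the Appendix.

\section{Adaptive procedure}\label{Ad}

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for $L_2$ norms and inner products, over $\cO$ unless the context indicates another space. Fix an arbitrarily large $\alpha^*$, and let $\cA$ be the set of integers $\beta$ with $1+d/2<\beta\le\alpha^*$. Note that $\beta\ge3$. Throughout, $n$ is large and
$$
\ve=(|\cO|/n)^{1/2}\,,\qquad \ell=\ln n\,,\qquad h_\beta=\ve^{2/(2\beta+d+3)}\,.
$$
Thus $\ve h_\beta^{-(d+3)/2}=h_\beta^\beta$.

\paragraph{Flow coordinates.}
Let $\cV$ be the set of $v\in C^2(\ov\cO)$ with positive outer normal derivative on $\partial\cO$. For $v\in\cV$ the flow $\Phi^v_t$ of $-\nabla v$ maps $\ov\cO$ into $\cO$ for all $t>0$. Put
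$$
T_v\varphi=\dv(\varphi\nabla v)\,,\qquad
U^v_t\varphi=(\varphi\circ\Phi^v_t)\det D\Phi^v_t\,,\qquad
G_v=\int_0^\infty U^v_t\,dt\,.
$$
The operator $G_v$ inverts $T_v$ along characteristics (Lemma~\ref{Le.tr}), as in Richter, 1981.

Up to a null set, we cut $\partial\cO$ into finitely many coordinate patches whose charts extend smoothly past their closures. We identify the patches with disjoint bounded open subsets of $\bbr^{d-1}$, with union $\Omega$. The map $X_v(t,y)=\Phi^v_t(y)$ is an injective local diffeomorphism of $(0,\infty)\times\Omega$ into $\cO$. Set
$$
J_v=|\det DX_v|\,,\qquad \Pi_v\varphi=J_v^{1/2}\,\varphi\circ X_v\,.
$$
Then $\Pi_v$ is a contraction from $L_2(\cO)$ to $L_2((0,\infty)\times\Omega)$.

\paragraph{Pilot estimators.}
Fix $K\in C^\infty(\ov\cO\times\bbr^d)$, supported in $|z|\le1$, such that $\int K(x,z)P(z)dz=P(0)$ for all polynomials $P$ of degree at most $\alpha^*+1$. We also require that $x+bz\in\cO$ on the support of $K$ for all $0<b\le b_0$. One obtains such a kernel by gluing, with a partition of unity in $x$, kernels supported in small balls of inward directions. Let
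$$
K_b(x,x')=b^{-d}K\big(x,(x'-x)/b\big)\,,\qquad S_b\varphi(x)=(K_b(x,\cdot),\varphi)\,.
$$
For a set $I$ of indices and a reference function $u^\circ$ define
$$
\wh u(I,u^\circ,b)=S_bu^\circ+\frac{|\cO|}{|I|}\sum_{i\in I}\big(Y_i-u^\circ(x_i)\big)K_b(\cdot,x_i)\,.
$$
Split the sample into blocks $I_0,I_1,I_2$ with $|I_0|=|I_2|=\lfloor n/\ell\rfloor$, and put $\ov u=\wh u(I_0,0,1/\ell)$. The pilot estimator associated with $\wh u$ is
$$
\wt f[\wh u]=\min(G_{\wh u}\,g,\,n)\quad\mbox{if }\wh u\in\cV\,,\qquad \wt f[\wh u]=0\quad\mbox{otherwise}.
$$

\paragraph{Weights.}
For $\beta\in\cA$ and each integer $N\ge1$ fix a smooth function $m=m_{\beta,N}$ on $\bbr^d$ which vanishes near the origin, is constant outside a compact set, and satisfies
$$
0\le m(\omega)\le|\omega|^\beta\,,\qquad m(\omega)\ge\min(|\omega|,N)^\beta\quad\mbox{for }|\omega|\ge1/N\,.
$$
Fix an orthonormal basis of $L_2(0,\infty)$ contained in $\cD=C_c^\infty(0,\infty)$. Finite complex matrices act on $L_2(0,\infty)$ through this basis. Fix also a countable subset of $C_c^\infty(\bbr^{d-1};{\mathbb C})$ which is dense for the uniform norm. A \emph{symbol} is a finite sum
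$$
M(y,\eta)=\sum_Q\one_Q(y)M_Q(\eta)\,,
$$
where the $Q$ are disjoint dyadic cubes with closures in $\Omega$, and the $M_Q$ are finite matrices with entries in that countable set. We denote by $\|M\|_\infty$ the supremum of its operator norm.

A \emph{weight} is a quadruple $\lambda=(\mu,\kappa,N,M)$, where $\mu,\kappa>0$ are rational and $\mu\kappa\le1$. Given $\beta$ and $\lambda$, put $h=\mu h_\beta$, $b=\kappa h$, $m=m_{\beta,N}$, $\wh u=\wh u(I_1,\ov u,b)$ and
$$
{\bf M}=\sum_Q\one_Q\,M_Q(hD_y)\,\one_Q\,,\qquad B_v=\Pi_v^*\,{\bf M}\,\Pi_v\,m(hD)\,.
$$
Here $m(hD)$ and $M_Q(hD_y)$ are Fourier multipliers applied to functions extended by zero. The weighted estimator is
\begin{equation}\label{west}
\wh f_{\beta,\lambda}={\rm Re}\,(1-B_{\wh u})\wt f[\wh u]\,,
\end{equation}
with the value $0$ if $\wh u\notin\cV$.

\begin{remark}
Pinsker's weights $(1-|h\omega|^\beta)_+$ can be written as $1-M|h\omega|^\beta$ with a scalar $|M|\le1$. In \eqref{west} the scalar becomes an operator. The bias is then controlled by $\|M\|_\infty$ alone, and only the variance requires an asymptotic calculation.
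\end{remark}

\paragraph{Selection.}
Enumerate the weights once and for all, and let $\Lambda_n$ consist of the first $\lfloor\ell\rfloor$ of them. Put $\ov f_\beta=\wt f[\wh u(I_2,0,h_\beta/\ell)]$. Start from $\wh f_{\max\cA+1}=0$ and go through $\beta\in\cA$ in decreasing order. At level $\beta$ let
$$
\cF_\beta=\{\wh f_{\beta+1}\}\cup\{\wh f_{\beta,\lambda}:\lambda\in\Lambda_n\}\,,\qquad
\wh f_\beta=\mathop{\rm argmin}_{\varphi\in\cF_\beta}\Big(\|\varphi-\ov f_\beta\|^2+\pen_\beta(\varphi)\Big)\,.
$$
The penalty is $0$ for $\varphi=\wh f_{\beta+1}$ and $h_\beta^{2\beta}/\ell$ for the other candidates. Ties are broken in a fixed order. The final estimator is
\begin{equation}\label{final}
\wh f_*=\wh f_{\min\cA}\,.
\end{equation}
Selection on a small held-out block is a standard device (see Nemirovski, 2000).

\section{Conditions}\label{Co}

Let $|\theta|_\alpha^2=\sum_{i_1,\dots,i_\alpha}\|\partial_{i_1}\cdots\partial_{i_\alpha}\theta\|^2$. For $r,\delta>0$ we consider the classes
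$$
W_\delta(f_0,r)=\{f\in H^\alpha(\cO):\ |f-f_0|^2_\alpha\le r\,,\ \|f-f_0\|\le\delta\}\,.
$$
We use the following conditions.
\begin{itemize}
\item[${\bf H}_1)$] \emph{The function $\sigma\in C^\infty(\ov\cO)$ is positive. The errors are independent of each other and of the design, with $\E\xi_i=0$, $\E\xi_i^2=1$ and $\E|\xi_i|^p\le c_p$ for all $p\ge2$. The fixed numbers $c_p$ are at least the Gaussian moments.}
\item[${\bf H}_2)$] \emph{$\alpha\in\cA$, $f_0\in H^\alpha(\cO)$ and $\min f_0>0$.}
\item[${\bf H}_3)$] \emph{The Hessian of $u_0=u_{f_0}$ is invertible at every critical point of $u_0$.}
\end{itemize}
We denote by $\cP$ the family of error laws allowed by ${\bf H}_1)$.

Under ${\bf H}_2)$, Hopf's lemma gives $u_0\in\cV$. By interpolation and Schauder's estimates (Gilbarg, Trudinger, 2001, Chapter 6), uniformly over $f\in W_\delta(f_0,r)$,
\begin{equation}\label{conv}
f\to f_0\ \mbox{ in }C^{1,1/4}(\ov\cO)\,,\qquad u_f\to u_0\ \mbox{ in }C^{2,1/4}(\ov\cO)\qquad\mbox{as }\delta\to0\,.
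\end{equation}
We always take $\delta$ so small that $f\ge f_0/2$ on the class. Then $u_f$ is bounded in $H^{\alpha+1}$. This follows by iterating elliptic regularity in $\Delta u_f=(g-\nabla f\cdot\nabla u_f)/f$, since multiplication by an element of $H^{\alpha-1}$ is bounded on $H^j$ for $0\le j\le\alpha-1$.

\begin{remark}
Condition ${\bf H}_3)$ holds on an open dense subset of the positive functions in $H^\alpha$ (Lemma~\ref{Le.gen}). It allows any number of minima and saddles. For example, it holds on the unit ball with $g\equiv d$ and $f_0\equiv1$, where $u_0=(|x|^2-1)/2$.
\end{remark}

\section{Main results}\label{Ma}

As in Galtchouk, Pergamenshchikov, 2008, the risk includes a supremum over the error laws:
$$
\cR_n(\wh f,f)=\sup_{\cP}\,\E_f\|\wh f-f\|^2\,.
$$

To define the constant, write $X=X_{u_0}$ and $J=J_{u_0}$. For $(y,\eta)\in\Omega\times\bbr^{d-1}$ define $\omega(t)\in\bbr^d$ and $k(t)$ by
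$$
DX(t,y)^{\top}\omega(t)=(0,\eta)\,,\qquad k(t)=|\omega(t)|\,.
$$
So $\omega(t)$ is the frequency at the point $X(t,y)$ of the wave $e^{i\eta\cdot y}$ carried inward by the flow. Let $R=R_{y,\eta}$ act on $q\in\cD$ by
\begin{equation}\label{R}
Rq(t)=\int_t^\infty\Big(\frac{J(s,y)}{J(t,y)}\Big)^{1/2}(\sigma f_0)(X(s,y))\,k^2(s)\,q(s)\,ds\,.
\end{equation}
With norms in $L_2(0,\infty)$, put
\begin{equation}\label{psi}
\psi(y,\eta)=\sup\sum_j\big(\|Rq_j\|-\|k^\alpha Rq_j\|\big)_+^2\,,
\end{equation}
where the supremum is over finite real orthonormal systems $(q_j)$ in $\cD$. Finally, let
$$
\varsigma(f_0)=(2\pi)^{1-d}\int_{\Omega\times\bbr^{d-1}}\psi(y,\eta)\,dy\,d\eta
$$
and
\begin{align}
\gamma_\alpha(f_0,r)&=\inf_{\mu>0}\big(r\mu^{2\alpha}+\varsigma(f_0)\mu^{-d-3}\big)\nonumber\\
&=(2\alpha+d+3)\Big(\frac r{d+3}\Big)^{\frac{d+3}{2\alpha+d+3}}\Big(\frac{\varsigma(f_0)}{2\alpha}\Big)^{\frac{2\alpha}{2\alpha+d+3}}\,.\label{gamma}
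\end{align}
The number $\varsigma(f_0)$ is an integral over the cotangent bundle of $\partial\cO$ and does not depend on the charts. Recall that $h_\alpha^{2\alpha}=(|\cO|/n)^{2\alpha/(2\alpha+d+3)}$.

\begin{theorem}\label{Th.up}
Under ${\bf H}_1)$--${\bf H}_3)$ we have $0<\varsigma(f_0)<\infty$, and for every $r>0$ the estimator \eqref{final} satisfies
$$
\lim_{\delta\to0}\,\limsup_{n\to\infty}\,h_\alpha^{-2\alpha}\sup_{f\in W_\delta(f_0,r)}\cR_n(\wh f_*,f)\le\gamma_\alpha(f_0,r)\,.
$$
\end{theorem}

No estimator does better, even if it knows $f_0$, $r$, $\alpha$ and $\sigma$.

\begin{theorem}\label{Th.lo}
Under ${\bf H}_1)$ and ${\bf H}_2)$, for every $r>0$ and every small $\delta>0$,
$$
\liminf_{n\to\infty}\,h_\alpha^{-2\alpha}\,\inf_{\wh f}\sup_{f\in W_\delta(f_0,r)}\cR_n(\wh f,f)\ge\gamma_\alpha(f_0,r)\,.
$$
The bound already holds for Gaussian errors.
\end{theorem}

\begin{remark}
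In a direct problem the analogue of \eqref{psi} is $(1-|\eta|^\alpha)_+^2$. With this function on the line, and with $d+3$ replaced by $1$, formula \eqref{gamma} gives the classical Pinsker constant.
\end{remark}

\begin{remark}
On the unit ball with $g\equiv d$ and $f_0\equiv\sigma\equiv1$, the function $\psi$ depends only on the length $l$ of the covector $\eta$. In this case
$$
k(t)=le^t\,,\qquad Rq(t)=l^2\int_t^\infty e^{2s-d(s-t)/2}q(s)\,ds\,,
$$
and $\varsigma(f_0)=(2\pi)^{1-d}|{\mathbb S}^{d-1}||{\mathbb S}^{d-2}|\int_0^1l^{d-2}\psi(l)\,dl$.
\end{remark}

\section{Upper bound}\label{Up}

By a diagonal argument, it is enough to bound the risk along arbitrary sequences $\delta_n\to0$, $f=f_n\in W_{\delta_n}(f_0,r)$ and error laws in $\cP$. We fix such sequences. Positive constants $C,c$ do not depend on $n$. For random variables we write $\zeta_n=O_*(a_n)$ if $(\E|\zeta_n|^p)^{1/p}=O(a_n)$ for every $p<\infty$.

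\begin{lemma}\label{Le.tr}
Under ${\bf H}_2)$, for all $v$ in a $C^2$ neighbourhood of $u_0$,
$$
\sup_x\det D\Phi^v_t(x)+\|U_t^v\|_{L_2\to L_2}\le Ce^{-ct}\,.
$$
Moreover, $G_vT_v\varphi=\varphi$ for $\varphi\in C^1(\ov\cO)$, and $\Pi_v$ is unitary.
\end{lemma}

This lemma is proved in the Appendix. The next three propositions assume ${\bf H}_1)$--${\bf H}_3)$ and are proved in Section~\ref{Pr}. The first linearizes the pilot. We put $\ve_*=\ve$ for the block $I_1$ and $\ve_*=\ell\ve$ for the other two blocks.

\begin{prop}\label{Pr.pilot}
Let $\beta\in\cA$, $\beta\le\alpha$ and $h_\beta/\ell\le b\le h_\beta$. Let $\wh u$ be $\wh u(I_1,\ov u,b)$ or $\wh u(I_2,0,b)$, and put
$$
v=S_bu_f\,,\qquad Z=\wh u-v\,,\qquad F=\dv(S_bf\,\nabla Z)\,,\qquad w=-G_vF\,.
$$
Then, with $C$ independent of $b$,
\begin{equation}\label{lin}
\|\wt f[\wh u]-f-w\|\le Cb^\beta+O_*(h_\beta^{\beta+c})\,.
\end{equation}
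Moreover, $\|w\|=O_*(\ve_*b^{-(d+3)/2})$, and $(w,e)=O_*(\ve_*b^{-2})$ uniformly over nonrandom unit vectors $e\in L_2(\cO)$.
\end{prop}

The second gives the risk of a fixed weight $\lambda$. On $L_2(0,\infty)$, let $m$ denote multiplication by $m_{\alpha,N}(\omega(t))$, and let ${\bf K}_\kappa$ denote multiplication by $\int K(X(t,y),z)e^{i\kappa\omega(t)\cdot z}dz$. Using the Hilbert--Schmidt norm, set
$$
\varsigma_\lambda=(2\pi)^{1-d}\int\big\|(1-M(y,\eta)\,m)R\,{\bf K}_\kappa\big\|^2_\HS\,dy\,d\eta\,.
$$
This number does not depend on $\mu$.

\begin{prop}\label{Pr.risk}
For every weight $\lambda$ we have $\|\wh f_{\alpha,\lambda}-f\|=O_*(h_\alpha^\alpha)$ and, with $C$ independent of $\lambda$,
\begin{align*}
\limsup_{n\to\infty}h_\alpha^{-\alpha}\big(\E\|\wh f_{\alpha,\lambda}-f\|^2\big)^{1/2}
&\le\big(\|M\|^2_\infty\,r\mu^{2\alpha}+\varsigma_\lambda\,\mu^{-d-3}\big)^{1/2}\\
&\quad+C\big(1+\|M\|_\infty\|m_{\alpha,N}\|_\infty\big)(\kappa\mu)^\alpha\,.
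\end{align*}
\end{prop}

The third shows that the family of weights is large enough.

\begin{prop}\label{Pr.choice}
We have $0<\varsigma(f_0)<\infty$. For every $\rho>0$ there is $N$ such that, for all sufficiently small $\kappa$, some symbol $M$ satisfies $\|M\|_\infty\le1+2\rho$ and $\varsigma_\lambda\le\varsigma(f_0)+\rho$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{Th.up}]
Choose $\mu$ close to the minimizer in \eqref{gamma}, and then choose $\rho$, $N$, $\kappa$ and $M$, in this order. By Propositions~\ref{Pr.risk} and~\ref{Pr.choice}, for any $\gamma'>\gamma_\alpha(f_0,r)$ we obtain a weight $\lambda$ with
\begin{equation}\label{good}
\limsup_{n\to\infty} h_\alpha^{-2\alpha}\,\E\|\wh f_{\alpha,\lambda}-f\|^2\le\gamma'\,.
\end{equation}
It belongs to $\Lambda_n$ for large $n$.

Let $E_\beta$ be the maximum of $|(\ov f_\beta-f,e)|$ over the normalized nonzero differences $e$ of candidates from all levels, including the zero function. There are $O(\ell^2)$ such differences, and they are independent of the block $I_2$. For $b=h_\beta/\ell$ we have $\ve_*b^{-2}=\ell^3h_\beta^{\beta+(d-1)/2}$. Since $d\ge2$, Proposition~\ref{Pr.pilot} gives
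\begin{equation}\label{Eb}
E_\beta\le C\ell^{-3}h_\beta^\beta+O_*(h_\beta^{\beta+c})\,,\qquad\beta\le\alpha\,.
\end{equation}
By the definition of $\wh f_\beta$, for every $\varphi\in\cF_\beta$,
$$
\|\wh f_\beta-f\|^2+\pen_\beta(\wh f_\beta)\le\|\varphi-f\|^2+\pen_\beta(\varphi)+2E_\beta\|\wh f_\beta-\varphi\|\,.
$$
The triangle inequality turns this into the oracle inequality
\begin{equation}\label{oracle}
\big(\|\wh f_\beta-f\|-E_\beta\big)^2+\pen_\beta(\wh f_\beta)\le\big(\|\varphi-f\|+E_\beta\big)^2+\pen_\beta(\varphi)\,.
\end{equation}
At level $\alpha$ it gives $\|\wh f_\alpha-f\|\le\|\wh f_{\alpha,\lambda}-f\|+2E_\alpha+\ell^{-1/2}h_\alpha^\alpha$. So $\wh f_\alpha$ also satisfies \eqref{good}, and $\|\wh f_\alpha-f\|=O_*(h_\alpha^\alpha)$.

Suppose that $\wh f_\alpha$ is first replaced at a level $\beta<\alpha$. Then \eqref{oracle} forces
$$
\ell^{-1/2}h_\beta^\beta\le\|\wh f_\alpha-f\|+E_\beta\,.
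$$
By \eqref{Eb} and the bound $h_\alpha^\alpha\le n^{-c}h_\beta^\beta$, this event has probability $O(n^{-p})$ for every $p$. In all cases \eqref{oracle} with $\varphi=\wh f_{\beta+1}$ gives $\|\wh f_*-f\|\le\|\wh f_\alpha-f\|+2\sum_{\beta<\alpha}E_\beta=O_*(1)$. The event therefore contributes $o(h_\alpha^{2\alpha})$ to the risk, and $\wh f_*$ satisfies \eqref{good}.
\end{proof}

\section{Lower bound}\label{Lo}

We take Gaussian errors. We may also assume that $f_0\in C^\infty(\ov\cO)$. Indeed, let smooth functions $f_1$ tend to $f_0$ in $H^\alpha$. For $r'<r$ we eventually have $W_{\delta/2}(f_1,r')\subset W_\delta(f_0,r)$. Each sum in \eqref{psi} is continuous in the conductivity, so $\liminf\varsigma(f_1)\ge\varsigma(f_0)$ by Fatou's lemma.

\subsection{Lower bound for parametric submodels}

Let $(f_z)$ be a smooth family of conductivities indexed by a finite-dimensional parameter $z$. Its Fisher information is
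$$
{\bf I}_{ij}(z)=\ve^{-2}\big(\sigma^{-1}\partial_{z_i}u_{f_z},\,\sigma^{-1}\partial_{z_j}u_{f_z}\big)\,.
$$
Let $z$ have a compactly supported $C^1$ density with finite Fisher information matrix ${\bf I}_0$. The van Trees inequality (see Gill, Levit, 1995) states that every bounded estimator $\wh z$ satisfies
\begin{equation}\label{vT}
\E\,(\wh z-z)(\wh z-z)^\top\ge\big(\E\,{\bf I}(z)+{\bf I}_0\big)^{-1}
\end{equation}
in the order of symmetric matrices.

\subsection{Parametric family of waves along the flow}

We use the elementary identity
\begin{equation}\label{elem}
\sup_{a\ge0}\Big(\frac a{1+a}\,x_1^2-a\,x_2^2\Big)=(x_1-x_2)_+^2\,,\qquad x_1,x_2\ge0\,.
\end{equation}
It shows that $\psi$ is the supremum of the continuous functions $\Psi_1-\Psi_2$ of $(y,\eta)$, where
$$
\Psi_1=\sum_j\frac{a_j}{1+a_j}\|Rq_j\|^2\,,\qquad\Psi_2=\sum_ja_j\|k^\alpha Rq_j\|^2\,,
$$
the system $(q_j)$ is as in \eqref{psi}, possibly empty, and $a_j>0$. Countably many of these functions suffice, and all are even in $\eta$.

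Fix $0<\varsigma'<\varsigma(f_0)$. By monotone convergence and uniform continuity we can choose:
\begin{itemize}
\item finitely many disjoint cubes $Q$ with closures in $\Omega$, with cutoffs $\chi_Q\in C_c^\infty(Q)$, $0\le\chi_Q\le1$;
\item finitely many disjoint cubes $Q'$ with closures in $\{\eta_1>0\}$;
\item one system $(q_j,a_j)$ for each pair $(Q,Q')$,
\end{itemize}
in such a way that $A_1-A_2>\varsigma'$, where
$$
A_l=2(2\pi)^{1-d}\sum_{Q,Q'}\int_{Q\times Q'}\chi_Q^2(y)\Psi_l(y,\eta)\,dy\,d\eta\,,\qquad l=1,2\,.
$$
Then $A_2>0$. Fix $0<r'<r$ and define $h\asymp h_\alpha$ by
\begin{equation}\label{hlow}
A_2\,\ve^2h^{-d-3}=r'h^{2\alpha}\,.
\end{equation}

An index $i$ consists of a pair $(Q,Q')$, an element $(q_j,a_j)$ of its system, a frequency $\nu$ of the trigonometric basis of $Q$ with $h\nu\in Q'$, and a choice of $e_i(y)=(2/|Q|)^{1/2}\cos(\nu\cdot y)$ or the corresponding sine. We write $q_i,a_i$ for that element. There are $O(h^{1-d})$ indices. In the coordinates $(t,y)$ define
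$$
D_i=J^{-1/2}\,(R_{y,h\nu}\,q_i)(t)\,\chi_Q(y)e_i(y)\,,\qquad
P_i=\sigma J^{-1/2}\,q_i(t)\,\chi_Q(y)e_i(y)\,.
$$
Both vanish for large $t$ and extend by zero to smooth functions on $\ov\cO$. The function $P_i$ also vanishes near $\partial\cO$. We will see that a change $D_i$ of the conductivity changes the potential by about $h^2P_i$.

Fix $\rho>0$. Let $\zeta_i$ be independent variables with a common symmetric, smooth, compactly supported density, with variance $1$ and Fisher information at most $1+\rho$. A smooth truncation of the Gaussian density, rescaled, has these properties. Put
$$
z_i=\sqrt{a_i}\,\zeta_i\,,\qquad\theta=\ve h^{-2}\sum_iz_iD_i\,,\qquad f_z=f_0+\theta\,.
$$

\begin{prop}\label{Pr.fam}
As $n\to\infty$, the following statements hold.
\begin{enumerate}
\item[(i)] On the support of the prior, $\|\theta\|_{H^j}\le Ch^{\alpha-j}$ for $0\le j\le\alpha$. In particular $f_z\to f_0$ in $C^1$, uniformly in $z$.
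\item[(ii)] $|\theta|_\alpha^2\to r'$ in probability.
\item[(iii)] The largest eigenvalue of $\E\,{\bf I}(z)$ is at most $1+o(1)$.
\end{enumerate}
\end{prop}

The proof is in Section~\ref{Pr.4}.

\subsection{Bayes risk}

Given an estimator $\wh f$, project $\wh f-f_0$ onto the ball of radius $Ch^\alpha$ in the span of the $D_i$. By (i), this does not increase the loss at any $f_z$, and the new loss is $O(h^{2\alpha})$. Write the projection as $\ve h^{-2}\sum_i\wh z_iD_i$. By (i) and (ii), $f_z\in W_\delta(f_0,r)$ with probability tending to one. Therefore
$$
\sup_{f\in W_\delta(f_0,r)}\cR_n(\wh f,f)\ge\ve^2h^{-4}\,\E\Big\|\sum_i(\wh z_i-z_i)D_i\Big\|^2-o(h^{2\alpha})\,,
$$
uniformly in $\wh f$.

By (iii), for large $n$ the right-hand side of \eqref{vT} is at least the diagonal matrix with entries $(1+\rho)^{-1}a_i/(1+a_i)$. We take its trace against the Gram matrix of the $D_i$. Adding the sine and cosine terms and passing to the limit in Riemann sums gives
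$$
h^{d-1}\sum_i\frac{a_i}{1+a_i}\|D_i\|^2\to A_1\,.
$$
So the minimax risk is at least $(1+\rho)^{-1}A_1\ve^2h^{-d-3}-o(h^{2\alpha})$. By \eqref{hlow},
$$
A_1\ve^2h^{-d-3}=r'h^{2\alpha}+(A_1-A_2)\ve^2h^{-d-3}\ge h_\alpha^{2\alpha}\inf_{\mu>0}\big(r'\mu^{2\alpha}+\varsigma'\mu^{-d-3}\big)\,.
$$
Letting $\rho\to0$, $r'\to r$ and $\varsigma'\to\varsigma(f_0)$ proves Theorem~\ref{Th.lo}. \qed

\section{Estimation on a fixed Sobolev ball}\label{Gl}

Let $\|\theta\|^2_\alpha=\|\theta\|^2+|\theta|^2_\alpha$ and $W=\{f:\|f-f_1\|^2_\alpha\le r\}$.

\begin{theorem}
Assume ${\bf H}_1)$, and suppose that every element of $W$ satisfies ${\bf H}_2)$ and ${\bf H}_3)$. This is the case if $f_1$ satisfies them and $r$ is small. Then
$$
\lim_{n\to\infty}h_\alpha^{-2\alpha}\inf_{\wh f}\sup_{f\in W}\cR_n(\wh f,f)=\sup_{f\in W}\gamma_\alpha\big(f,\,r-\|f-f_1\|_\alpha^2\big)\in(0,\infty)\,,
$$
and $\wh f_*$ attains this limit.
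\end{theorem}

\begin{proof}
For $f_0\in W$ put $r_0=r-\|f_0-f_1\|^2_\alpha$. A sequence that is bounded in $H^\alpha$ and tends to zero in $L_2$ tends to zero weakly in $H^\alpha$. So, for $0<r'<r_0$ and small $\delta$, we have $W_\delta(f_0,r')\subset W$. Theorem~\ref{Th.lo} gives the lower bound.

For the upper bound, take $f_n\in W$ along which the upper limit of the normalized maximal risk of $\wh f_*$ is attained. A subsequence converges weakly in $H^\alpha$, and strongly in $L_2$, to some $f_0\in W$. Along it $\limsup|f_n-f_0|^2_\alpha\le r_0$. By Theorem~\ref{Th.up}, the upper limit is at most $\gamma_\alpha(f_0,r'')<\infty$ for every $r''>r_0$.
\end{proof}

\section{Conclusions}\label{Cn}

Theorems~\ref{Th.up} and~\ref{Th.lo} determine the exact asymptotic minimax risk in Darcy's problem near a generic conductivity, for every smooth domain and smooth positive source. The constant has Pinsker's form. The integrated noise variance is replaced by $\varsigma(f_0)$, an integral of the values of convex problems on the flow lines (see Lemma~\ref{Le.dual}). We do not have a closed form for these values.

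The upper bound does not cover potentials with degenerate critical points. The smoothness is an integer in a bounded range. As in Wang, 2026, the boundary values of $f$ are not prescribed; prescribing them may change the constant. We make no claim about the computational cost of the procedure or its behaviour in small samples.

\section{Proofs}\label{Pr}

To pass from pointwise moments to uniform ones we use the scaled Sobolev inequality
\begin{equation}\label{sob}
\|\varphi\|_\infty\le C_p\,b^{-d/p}\big(\|\varphi\|_{L_p}+b\|\nabla\varphi\|_{L_p}\big)\,,\qquad p>d\,,\quad 0<b\le1\,.
\end{equation}
For large $p$ it costs an arbitrarily small power of $b$.

\subsection{Proof of Proposition~\ref{Pr.pilot}}\label{Pr.1}

\emph{The noise.} For a block $I$ with reference function $u^\circ$, put
$$
\cN(\varphi)=\frac{|\cO|}{|I|}\sum_{i\in I}\big(Y_i-u^\circ(x_i)\big)\varphi(x_i)-\int_\cO(u_f-u^\circ)\varphi\,dx\,.
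$$
This is a centred linear functional, and $Z(x)=\cN(K_b(x,\cdot))$. Rosenthal's inequality gives, uniformly over nonrandom $\varphi$,
\begin{equation}\label{ros}
\cN(\varphi)=O_*\big(\ve_*(\|\varphi\|+\ve\|\varphi\|_\infty)\big)
\end{equation}
for the blocks $I_0$ and $I_2$. By \eqref{sob}, all moments of $\|\ov u-u_f\|_\infty$ then tend to zero. Conditioning on $I_0$, we obtain \eqref{ros} for $I_1$ as well. For this block we also have
\begin{equation}\label{var}
\E|\cN(\varphi)|^2\le\frac{|\cO|}{|I_1|}\int_\cO\big(\sigma^2+\E(u_f-\ov u)^2\big)|\varphi|^2dx\le(1+o(1))\,\ve^2\|\sigma\varphi\|^2\,.
\end{equation}

By \eqref{conv}, $v\to u_0$ in $C^2$ and $S_bf\to f_0$ in $C^1$. Also $\|v\|_{C^3}+\|S_bf\|_{C^2}\le C/b$. Since $\ve b^{-(d+1)/2}\le1$, \eqref{ros} gives $\nabla^jZ(x)=O_*(\ve_*b^{-j-d/2})$. Hence, by \eqref{sob},
\begin{equation}\label{Th}
\Theta:=\sum_{j=0}^3b^{j-2}\|Z\|_{C^j}=O_*(h_\beta^{\beta-3/4})\,,\qquad\|F\|_\infty+b\|\nabla F\|_\infty\le C\Theta\,.
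\end{equation}
The complement of the event $\Xi=\{\Theta\le h_\beta\}$ has probability $O(n^{-p})$ for every $p$. On $\Xi$, Lemma~\ref{Le.tr} applies to $\wh u$, and $\wt f[\wh u]=G_{\wh u}g$.

\emph{Averaging along the flow.} We write $\Phi_t,U_t$ for $\Phi^v_t,U^v_t$. We have $F(x)=\cN(H_x)$, where $H_x$ is supported in the ball of radius $b$ about $x$ and
\begin{equation}\label{Hx}
H_x(x+bz)=b^{-d-2}\big(f_0(x)\Delta_zK(x,z)+o(1)\big)
\end{equation}
uniformly. Let $V=|\nabla v(x)|$. For $0\le t\le1$, Gronwall's inequality gives $|\nabla v(\Phi_tx)|\asymp V$. If $t,t'\in[0,1]$ and $l=|\Phi_tx-\Phi_{t'}x|$, then $l\le CV$, and Taylor's formula gives
$$
c|t-t'|V^2\le|v(\Phi_tx)-v(\Phi_{t'}x)|\le C(Vl+l^2)\le CVl\,.
$$
So the supports of $H_{\Phi_tx}$ and $H_{\Phi_{t'}x}$ are disjoint unless $|t-t'|\le Cb/V$. For any function $\chi$ with $|\chi|\le1$ it follows that $\int_0^1\chi(t)U_tF(x)dt=\cN(H)$, where
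\begin{equation}\label{tube}
\|H\|^2\le Cb^{-d-3}\min\big(b^{-1},|\nabla v(x)|^{-1}\big)\,,\qquad\ve\|H\|_\infty\le Cb^{-(d+3)/2}\,.
\end{equation}

By ${\bf H}_3)$, the maps $\nabla v$ are uniformly bi-Lipschitz near the finitely many critical points of $u_0$, and bounded away from zero elsewhere. Since $d\ge2$,
\begin{equation}\label{ui}
\int_\cO|\nabla v|^{-3/2}dx\le C\,,
\end{equation}
and the same holds for $u_0$. Put $\tau=\ve_*b^{-(d+3)/2}$. By \eqref{ros}, \eqref{tube}, \eqref{ui} and Minkowski's inequality, $\|\int_0^1\chi(t)U_tF\,dt\|=O_*(\tau)$.

For $L\ge1$ let $\chi_L(t)=\min(1,(L+1-t)_+)$ and
$$
w_L=-\int_0^\infty\chi_L(t)U_tF\,dt\,.
$$
The continuity equation $\partial_tU_tF=-T_vU_tF$ gives $F+T_vw_L=\int_L^{L+1}U_tF\,dt$. Cut the time axis into unit intervals, and use the semigroup property and Lemma~\ref{Le.tr}. Uniformly in $L$, we get
\begin{equation}\label{wL}
\|w\|=O_*(\tau)\,,\qquad\|w-w_L\|+\|F+T_vw_L\|=O_*(e^{-cL}\tau)\,.
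\end{equation}
From \eqref{Th}, Gronwall's inequality and $\|v\|_{C^3}\le C/b$ we also get
\begin{equation}\label{wC1}
\|w_L\|_\infty+b\|\nabla w_L\|_\infty\le Ce^{CL}\Theta\,.
\end{equation}

\emph{The expansion.} On $\Xi$, the identity $G_{\wh u}T_{\wh u}=1$ applied to $S_bf+w_L$ gives
$$
\wt f[\wh u]-S_bf-w_L=-G_{\wh u}\Big[(T_vS_bf-g)+(F+T_vw_L)+\dv(w_L\nabla Z)\Big]\,.
$$
By Lemma~\ref{Le.com}, the first term in the brackets and $S_bf-f$ have norms at most $Cb^\beta$. The second term is bounded in \eqref{wL}. The third is at most $Ce^{CL}\Theta^2$, and $\Theta^2=O_*(h_\beta^{\beta+3/2})$ because $\beta\ge3$. Choose $L$ so that $e^{CL}=h_\beta^{-1}$. Since $\tau$ equals $h_\beta^\beta$ up to powers of $\ell$, this proves \eqref{lin} on $\Xi$. Off $\Xi$ the left-hand side of \eqref{lin} is at most $Cn+\|w\|$, so its contribution to every moment is negligible.

Finally, $(w,e)=-\cN(\varphi)$ with $\varphi=\int H_x\,(G_v^*e)(x)\,dx$. Here $\|\varphi\|\le Cb^{-2}$ and $\|\varphi\|_\infty\le Cb^{-2-d/2}$, so \eqref{ros} gives the last claim. \qed

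\subsection{Proof of Proposition~\ref{Pr.risk}}

We use the notation of Section~\ref{Pr.1} for the block $I_1$, with $\beta=\alpha$, $h=\mu h_\alpha$ and $b=\kappa h$. The constants below may depend on $\lambda$, except the one taken from \eqref{lin}. The operator ${\bf M}$ has norm at most $\|M\|_\infty$, and it involves only times in a compact interval $[t_0,t_1]\subset(0,\infty)$. Let $\cO'$ be a compact neighbourhood in $\cO$ of $X([t_0,t_1]\times\partial\cO)$.

\emph{The bias.} Take $\chi\in C_c^\infty(\cO)$ with $0\le\chi\le1$ and $\chi=1$ near $\cO'$. The operator $m(hD)$ is a multiple of the identity plus convolution with a Schwartz kernel at scale $h$. So $m(hD)((1-\chi)f)$ and its gradient are $O(h^p)$ on $\cO'$ for every $p$. Since $m$ vanishes near the origin, $\|m(hD)(\chi f_0)\|=o(h^\alpha)$. Since $f\to f_0$ in $H^{\alpha-1}$, we have $|\chi(f-f_0)|_\alpha\le\sqrt r+o(1)$. By Plancherel's theorem,
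\begin{equation}\label{bias}
\|B_{v'}f\|\le\|M\|_\infty\|m(hD)f\|_{L_2(\cO')}\le\|M\|_\infty\,h^\alpha\big(\sqrt r+o(1)\big)
\end{equation}
for $v'=v$, and on $\Xi$ also for $v'=\wh u$.

On $\Xi$, the error $\wh f_{\alpha,\lambda}-f$ is the real part of
\begin{equation}\label{dec}
(1-B_{\wh u})(\wt f[\wh u]-f)-B_{\wh u}f\,.
\end{equation}
Off $\Xi$ its norm is $O(n)$. With Proposition~\ref{Pr.pilot}, this proves the moment bound. Now fix $L$. By \eqref{lin} and \eqref{wL}, replacing $\wt f[\wh u]-f$ by $w_L$ in \eqref{dec} changes the root mean square norm by at most
\begin{equation}\label{cost}
\big(1+\|M\|_\infty\|m\|_\infty\big)Cb^\alpha+O(e^{-cL}h^\alpha)+o(h^\alpha)\,.
\end{equation}

\emph{Removing the estimated flow.} For $v'\in\{v,\wh u\}$ put $\Delta(v')=\|w_L-B_{v'}(w_L+f)\|^2$ and $\varphi_{v'}={\bf M}\Pi_{v'}m(hD)(w_L+f)$. On $\Xi$ both maps $\Pi_{v'}$ are unitary, so
$$
\Delta(v')=\|w_L\|^2-2\,{\rm Re}\,(\Pi_{v'}w_L,\varphi_{v'})+\|\varphi_{v'}\|^2\,.
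$$
Only $t\in[t_0,t_1]$ enters the last two terms. For these $t$, Gronwall's inequality gives $|X_{\wh u}-X_v|\le Cb\Theta$. Liouville's formula $\partial_t\ln J_v=-\Delta v\circ X_v$ and $\|v\|_{C^3}\le C/b$ then give $|J_{\wh u}-J_v|\le C\Theta$. Thus
$$
|\Pi_{\wh u}\varphi-\Pi_v\varphi|\le C\Theta\,\sup_{\cO'}\big(|\varphi|+b|\nabla\varphi|\big)\,.
$$
By \eqref{wC1}, the supremum is $O(\Theta)$ for $\varphi=w_L$ and for $\varphi=m(hD)w_L$. It is $O(h)$ for $\varphi=m(hD)f$, because $m(0)=0$ and $f$ is bounded in $C^1$. So each factor in $\Delta$ changes by $O_*(h^{\alpha+1/4})$, while its norm is $O_*(h^\alpha)$. It follows that $\E\,\one_\Xi|\Delta(\wh u)-\Delta(v)|=o(h^{2\alpha})$. As $B_v$ is nonrandom and $w_L$ is centred,
\begin{equation}\label{bv}
\E\Delta(v)=\|B_vf\|^2+\E\|\Pi_v(1-B_v)w_L\|^2\,.
\end{equation}

\emph{The variance.} Fix $y\in\Omega$ not on the boundary of a cube of $M$. We say that a sequence $\cN(H)$ has \emph{profile} $P(s,\eta)$ if the functions
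$$
(s,z)\mapsto h^{d+1}\,\Pi_v(\sigma H)(s,y+hz)\,,
$$
extended by zero, converge in $L_2((0,\infty)\times\bbr^{d-1})$ to a function whose Fourier transform $\int e^{i\eta\cdot z}(\cdot)\,dz$ is $P$. By \eqref{var} and Plancherel's theorem, in that case
\begin{equation}\label{prof}
\limsup_{n\to\infty}\ve^{-2}h^{d+3}\,\E|\cN(H)|^2\le(2\pi)^{1-d}\int|P|^2ds\,d\eta\,.
\end{equation}

Let $t_n\to t>0$, $z_n\to z_0$, $y_n=y+hz_n$ and $x=X_v(t_n,y_n)$. Then $w_L(x)=\cN(H^L_x)$ with
$$
H^L_x=-\int_{t_n}^\infty\chi_L(s'-t_n)\frac{J_v(s',y_n)}{J_v(t_n,y_n)}\,H_{X_v(s',y_n)}\,ds'\,.
$$
We evaluate this function at $X_v(s,y+hz)$ and substitute $s'=s-hl$. On compact sets $X_v\to X$ in $C^1$, and the maps $X_v$ are uniformly bi-Lipschitz. By \eqref{Hx}, for $s\ne t$ the quantity $h^{d+1}H^L_x(X_v(s,y+hz))$ tends to
$$
-\one_{\{s>t\}}\,\chi_L(s-t)\,\frac{J(s,y)}{J(t,y)}\,\frac{f_0(X)}{\kappa^{d+2}}\int_\bbr(\Delta_zK)\Big(X,\frac{DX\,(l,z-z_0)}{\kappa}\Big)dl\,,
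$$
where $X$ and $DX$ are taken at $(s,y)$. These functions are uniformly bounded and have uniformly bounded supports, so they converge in $L_2$ too. For any integrable $\varphi$ on $\bbr^d$,
$$
\int\varphi\big(DX\,(l,z)\big)e^{i\eta\cdot z}\,dl\,dz=\frac1{J(s,y)}\int\varphi(x')e^{i\omega(s)\cdot x'}dx'\,.
$$
Comparing with \eqref{R}, we find that $(\Pi_vw_L)(t_n,y_n)$ has profile
\begin{equation}\label{prof1}
e^{i\eta\cdot z_0}R^L(t,s)\,,
\end{equation}
where $R^L(t,s)$ is $\chi_L(s-t)$ times the kernel of $R\,{\bf K}_\kappa$.

The operators $m(hD)$ and ${\bf M}$ are integrals of such evaluations. A shift of $x$ by $hz'$, with $z'\in\bbr^d$, leaves the limit $t$ unchanged and adds $\omega(t)\cdot z'$ to $\eta\cdot z_0$. So $m(hD)$ multiplies \eqref{prof1} by $m(\omega(t))$. In the same way, ${\bf M}$ applies the matrix $M(y,\eta)$ in the variable $t$. Dominated convergence justifies both steps. Indeed, the convolution kernels decay rapidly, and \eqref{tube} gives
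$$
h^{d+3}\|H_x^L\|^2\le C_L\min\big(h^{-1},|\nabla v(x)|^{-1}\big)\,.
$$
In particular $h^{d+3}\|H^L_{x+hz'}\|^2\le C(1+|z'|)$ when $|\nabla v(x)|$ is bounded below, which is the case for bounded $t$.

Thus $\Pi_v(1-B_v)w_L(t,y)$ has profile $[(1-Mm)R^L](t,s)$, and its normalized variance is bounded on each set $t\le t_2$. For $t_2>t_1$, the region $t>t_2$ contributes at most $C_L\int_{\Phi_{t_2}(\cO)}|\nabla v|^{-1}dx$ to the normalized integrated variance. By \eqref{ui} and Lemma~\ref{Le.tr}, this tends to zero as $t_2\to\infty$, uniformly in $n$. Integrating \eqref{prof} over $(t,y)$ with Fatou's lemma, we obtain
$$
\limsup_{n\to\infty}\frac{h^{d+3}}{\ve^2}\,\E\|\Pi_v(1-B_v)w_L\|^2\le(2\pi)^{1-d}\int\|(1-Mm)R^L\|^2_\HS\,dy\,d\eta\,.
$$
By \eqref{HS} below, $\int\|R\,{\bf K}_\kappa\|^2_\HS\,dy\,d\eta<\infty$. So the right-hand side tends to $\varsigma_\lambda$ as $L\to\infty$. Together with \eqref{bias}, \eqref{cost} and \eqref{bv}, this proves the proposition. \qed

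\subsection{Proof of Proposition~\ref{Pr.choice}}

\emph{Preliminaries.} By Lemma~\ref{Le.tr}, $J(s,y)/J(t,y)\le Ce^{-c(s-t)}$ for $s\ge t$. The linear map $\eta\mapsto\omega(s)$ is a bijection onto the hyperplane orthogonal to $\nabla u_0(X(s,y))$, and $d\eta=J\,|\nabla u_0|^{-1}d\omega$. Therefore, for a bounded rapidly decreasing function $\phi$,
\begin{equation}\label{HS}
\int\|R\,\phi(k)\|^2_\HS\,dy\,d\eta\le C\int k^4\phi^2(k)\,d\eta\,ds\,dy\le C_\phi\int_\cO\frac{dx}{|\nabla u_0|}<\infty\,.
\end{equation}
For fixed $\kappa$, the multiplier ${\bf K}_\kappa$ is dominated by such a function of $k$. It is bounded uniformly in $\kappa$ and tends to $1$ pointwise as $\kappa\to0$.

Let $\Gamma$ be the operator with kernel $\one_{\{s>t\}}(J(s,y)/J(t,y))^{1/2}$. It is bounded uniformly in $y$. For a Lipschitz function $\chi$, $q\in\cD$ and $\varphi=Rq$, integration by parts gives
\begin{equation}\label{ibp}
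R(\chi q)=\chi\varphi+\Gamma(\chi'\varphi)\,.
\end{equation}
Finally, $\omega'=\nabla^2u_0(X)\,\omega$, so $|k'|\le Ck$.

\emph{An integrable majorant.} Take $\chi=\chi_0(k/A)$, where $\chi_0$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Put $V_0=R\chi$. By \eqref{ibp}, $\|Rq-V_0q\|\le C_0\|\one_{\{k\ge A\}}Rq\|$, where $C_0$ does not depend on $A,y,\eta$. Fix $A\ge1$ with $A^\alpha\ge C_0$. For $N\ge A$ we get
\begin{equation}\label{V0}
\|Rq-V_0q\|\le\|mRq\|\le\|k^\alpha Rq\|\,,\qquad q\in\cD\,.
\end{equation}
So $\psi\le\|V_0\|^2_\HS$, and $\varsigma(f_0)<\infty$ by \eqref{HS}. For small $\eta\ne0$ we have $k\le1/2$ on $[0,1]$. Taking one $q$ supported in $(0,1)$ shows that $\psi>0$ there. Thus $\varsigma(f_0)>0$.

\emph{Replacing $k^\alpha$ by $m$.} Every trajectory of $-\nabla u_0$ converges to a critical point. By the stable manifold theorem, those which do not converge to a local minimum fill a null set. So for almost every $(y,\eta)$ we have $k'\ge ck>0$ for large $t$. Fix such a pair; constants may now depend on it. Then $k(t)\to\infty$, and $k^\alpha\Gamma k^{-\alpha}$ is bounded.

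By Lemma~\ref{Le.dual} there is $V$ with $\|V\|^2_\HS=\psi$ and $\|Rq-Vq\|\le\|k^\alpha Rq\|$ on $\cD$. By continuity this inequality holds for all $q\in L_2$ with bounded support. Let $\chi$ equal $1$ on $[0,L]$, decrease linearly to $0$ on $[L,2L]$, and vanish afterwards. Put $V_1=V\chi$. By \eqref{ibp}, with $\varphi=Rq$,
\begin{align*}
\|Rq-V_1q\|&\le\|R((1-\chi)q)\|+\|k^\alpha R(\chi q)\|\\
&\le C\|\one_{\{t\ge L\}}\varphi\|+(1+C/L)\,\|\one_{\{t\le2L\}}k^\alpha\varphi\|\,.
\end{align*}
For large $N$ we have $m=k^\alpha$ on $[0,2L]$ and $m\ge\inf_{t\ge L}k^\alpha(t)$ on $[L,\infty)$. Taking first $L$ and then $N$ large, we obtain
\begin{equation}\label{V1}
\|Rq-V_1q\|\le(1+\rho)\|mRq\|\,,\qquad\|V_1\|_\HS^2\le\psi\,.
\end{equation}

\emph{Choice of the symbol.} Let $\psi_{N,\kappa}(y,\eta)$ be the infimum of $\|(1-Mm)R\,{\bf K}_\kappa\|^2_\HS$ over operators $M$ with $\|M\|\le1+\rho$. By \eqref{V0} and \eqref{V1}, for $l=0,1$ the map $mRq\mapsto Rq-V_lq$ extends to such an operator, and for it $(1-Mm)R\,{\bf K}_\kappa=V_l{\bf K}_\kappa$. Consequently $\psi_{N,\kappa}\le C\|V_0\|_\HS^2$ for $N\ge A$, with $C$ independent of $(y,\eta)$, and
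$$
\limsup_{N\to\infty}\,\limsup_{\kappa\to0}\,\psi_{N,\kappa}\le\psi\quad\mbox{a.e.}
$$
Since $mR\,{\bf K}_\kappa$ is Hilbert--Schmidt, the infimum may be restricted to a fixed countable set of finite matrices. So $\psi_{N,\kappa}$ is measurable, and nearly minimizing matrices can be chosen measurably. Two applications of Fatou's lemma give an $N$ such that, for all small $\kappa$, some measurable $M(y,\eta)$ of norm at most $1+\rho$ satisfies $\varsigma_\lambda<\varsigma(f_0)+\rho$.

Now truncate the matrices to a fixed size, average over small dyadic cubes in $y$, and cut off and mollify in $\eta$. These operations preserve the norm bound. By \eqref{HS} and dominated convergence, they change $\varsigma_\lambda$ arbitrarily little. A last uniform approximation of the entries gives a symbol of norm at most $1+2\rho$. \qed

\subsection{Proof of Proposition~\ref{Pr.fam}}\label{Pr.4}

For a vector ${\bf c}=(c_i)$, a \emph{wave sum} is a function $\sum_{i,\pm}c_iA_i^\pm(t,y)e^{\pm{\rm i}\nu_i\cdot y}$. Here $\nu_i$ is the frequency of the index $i$, and the amplitudes are supported in a fixed compact subset of $[0,\infty)\times Q$, where $Q$ is its cube. Each derivative of the amplitudes is bounded uniformly in $i$ and $n$. A wave sum $\Sigma$ satisfies
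\begin{equation}\label{wave}
\|\Sigma\|_{H^j}\le C_jh^{-j}|{\bf c}|\,,\qquad|(\Sigma,\varphi)|\le Ch^2|{\bf c}|\,\|\varphi\|_{H^2}\,.
\end{equation}
To prove the first bound for $j=0$, replace $y$ by a free variable $y'$ in the amplitudes and bound the supremum over $y'$ by the $H^d$ norm in $y'$. Then integrate over $y\in Q$ using orthogonality; each frequency occurs a bounded number of times. The case $j>0$ follows because a derivative of a wave sum is $h^{-1}$ times a wave sum. For the second bound, integrate by parts twice in $y_1$ and use that the first coordinate of $h\nu_i$ is bounded below.

(i) The function $\ve^{-1}h^2\theta$ is a wave sum with $|z|\le Ch^{(1-d)/2}$. The claim follows from \eqref{wave}, \eqref{hlow} and interpolation.

(ii) The gradient in $x$ of the phase $\nu\cdot y$ has length $k/h$, where $k$ is taken at $\eta=h\nu$. The leading term of the derivatives of $D_i$ comes from the phase. Adding sine and cosine terms, we get
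$$
\E|\theta|^2_\alpha=\ve^2h^{-4}\sum_ia_i|D_i|_\alpha^2=\ve^2h^{-2\alpha-d-3}\big(A_2+o(1)\big)\to r'\,.
$$
By \eqref{wave}, $|\theta|^2_\alpha$ is a quadratic form in $O(h^{1-d})$ independent bounded centred variables, and its matrix has norm $O(h^{d-1})$. Its variance is bounded by a constant times the squared Hilbert--Schmidt norm of that matrix, which is $O(h^{d-1})$.

(iii) Put $D=\sum c_iD_i$, $P=\sum c_iP_i$ and $f=f_z$. The functions $q_i(t)e_i(y)\one_Q(y)$ are orthonormal, so $\|P/\sigma\|\le|{\bf c}|$. In flow coordinates $\nabla u_0=-\partial_t$, and \eqref{R} gives
$$
\dv(D_i\nabla u_0)=-J^{-1}\partial_t(JD_i)=f_0k^2P_i\,.
$$
The leading term of $h^2\dv(f_0\nabla P_i)$ is $-f_0k^2P_i$. Thus
$$
\dv(D\nabla u_0)+h^2\dv(f_0\nabla P)=h\Sigma
$$
for a wave sum $\Sigma$. The derivative $\dot u$ of $u_f$ in the direction $D$ vanishes on $\partial\cO$ and solves $\dv(f\nabla\dot u)=-\dv(D\nabla u_f)$. Hence
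$$
\dv\big(f\nabla(\dot u-h^2P)\big)=-h\Sigma-\dv\big(D\nabla(u_f-u_0)+h^2\theta\nabla P\big)\,.
$$
Test this equation against the solution $\varphi\in H^2\cap H_0^1$ of $\dv(f\nabla\varphi)=\dot u-h^2P$. By (i), $\|\varphi\|_{H^2}\le C\|\dot u-h^2P\|$. Using \eqref{wave}, we get
$$
\|\dot u-h^2P\|\le C|{\bf c}|\big(h^3+\|\nabla(u_f-u_0)\|_\infty+h\|\theta\|_\infty\big)\le C|{\bf c}|\big(h^3+\|\theta\|_{C^{1/2}}\big)\,.
$$
The last step is the Schauder estimate for $\dv(f\nabla(u_f-u_0))=-\dv(\theta\nabla u_0)$; see Gilbarg, Trudinger, 2001, Section 8.11.

At each point, $\nabla^j\theta(x)$ is a sum of independent bounded symmetric variables, so Khintchine's inequality gives $\nabla^j\theta(x)=O_*(h^{\alpha-j})$. By \eqref{sob} and interpolation, $\|\theta\|_{C^{1/2}}=O_*(h^{\alpha-3/4})$. Since $\alpha\ge3$, we conclude that, uniformly in ${\bf c}$,
$$
{\bf c}^\top\E\,{\bf I}(z)\,{\bf c}=h^{-4}\,\E\|\dot u/\sigma\|^2\le(1+o(1))|{\bf c}|^2\,.
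$$
This proves (iii). \qed

\appendix
\section{Appendix}

\subsection{Proof of Lemma~\ref{Le.tr}}

For $\varphi\in C^1(\ov\cO)$, Liouville's formula gives $\partial_tU^v_t\varphi=-U^v_tT_v\varphi$. If $v$ is close to $u_0$ in $C^2$, then $v\in\cV$ and $T_vf_0\ge g/2\ge cf_0$. So $U_t^vf_0\le e^{-ct}f_0$, which bounds $\det D\Phi_t^v$. A change of variables gives $\|U^v_t\varphi\|^2\le\sup_x\det D\Phi^v_t(x)\,\|\varphi\|^2$. Integrating the first identity over $t$ gives $G_vT_v\varphi=\varphi$.

A point outside $X_v([0,t]\times\partial\cO)$ lies in $\Phi^v_t(\cO)$, and this set has volume at most $Ce^{-ct}$. So the image of $X_v$ has full measure and $\Pi_v$ is unitary. \qed

\subsection{The smoothed equation}

A termwise bound would give only $b^{\beta-1}$ in the next lemma. The extra factor $b$ comes from the commutator identity of Constantin, E, Titi, 1994.

\begin{lemma}\label{Le.com}
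Let $\beta\in\cA$. If $f$ is bounded in $H^\beta$ and $u_f$ is bounded in $H^{\beta+1}$, then
$$
\|S_bf-f\|+\|\dv(S_bf\,\nabla S_bu_f)-g\|\le Cb^\beta\,.
$$
\end{lemma}

\begin{proof}
Put $S=S_b$. The $x$-derivatives of $K$ annihilate polynomials of degree at most $\alpha^*+1$. So Taylor's formula gives, for $i\in\{0,1\}$ and $i\le j\le\beta+1$,
\begin{equation}\label{tay}
\|S\varphi-\varphi\|_{H^i}+\|\nabla S\varphi-S\nabla\varphi\|_{H^i}\le Cb^{j-i}\|\varphi\|_{H^j}\,.
\end{equation}
This bounds $Sf-f$. It also allows us to replace $\nabla Su_f$ by $Sa$, where $a=\nabla u_f$. Note that $f$ and $a$ are bounded in $H^\beta$, hence in $C^1$. With $\delta\varphi=\varphi(x+bz)-\varphi(x)$ we have
$$
Sf\,Sa=S(fa)+(Sf-f)(Sa-a)-\int K\,\delta f\,\delta a\,dz\,.
$$
By \eqref{tay}, $\dv S(fa)=g+O(b^\beta)$ in $L_2$. The second term is $O(b^\beta)$ in $H^1$, since each factor is $O(b)$ uniformly and $O(b^{\beta-1})$ in $H^1$.

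The divergence of the third term is a sum of integrals $\int K'\,\delta\varphi\,\delta\phi\,dz$. Here $K'$ is $K$ or one of its $x$-derivatives, $\varphi$ is bounded in $H^{\beta-1}$, and $\phi$ is bounded in $H^\beta$. Expand $\delta\varphi$ to degree $\beta-2$. The remainder is $O(b^{\beta-1})$ in $L_2$ and $|\delta\phi|\le Cb$, so it contributes $O(b^\beta)$. In the term of degree $j$, $1\le j\le\beta-2$, expand $\delta\phi$ to degree $\beta-j-1$. The polynomial part is annihilated by $K'$. What remains is $b^\beta$ times an average of products
$$
\nabla^j\varphi(x)\,\nabla^{\beta-j}\phi(x+tbz)\,,\qquad0\le t\le1\,.
$$
Since $\beta-1>d/2$, Sobolev's embedding bounds the two factors in $L_{2(\beta-1)/j}$ and $L_{2(\beta-1)/(\beta-1-j)}$. By H\"older's inequality the products are bounded in $L_2$.
\end{proof}

\subsection{Duality between priors and filters}

The next lemma is a form of the known duality between minimax linear estimators and Gaussian priors (see Pilz, 1986).

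\begin{lemma}\label{Le.dual}
If the quantity $\psi$ in \eqref{psi} is finite, then
$$
\psi=\min\big\{\|V\|_\HS^2:\ \|Rq-Vq\|\le\|k^\alpha Rq\|\ \mbox{ for all }q\in\cD\big\}\,.
$$
\end{lemma}

\begin{proof}
Every feasible $V$ satisfies $\|Vq_j\|\ge(\|Rq_j\|-\|k^\alpha Rq_j\|)_+$, so $\|V\|^2_\HS\ge\psi$.

Conversely, let $\cD'\subset\cD$ be finite-dimensional and let $\rho>0$. Minimize $\|V\|_\HS^2$ over $V:\cD'\to R\cD'$ subject to
$$
\|Rq-Vq\|^2\le\|k^\alpha Rq\|^2+\rho\|q\|^2\,,\qquad q\in\cD'\,.
$$
This is a convex matrix inequality, and $V=R$ is strictly feasible. So strong duality holds, with a positive semidefinite Lagrange multiplier. Let $a_j$ and $q_j$ be its eigenvalues and orthonormal eigenvectors. The minimum equals
\begin{align*}
&\min_V\sum_j\Big(\|Vq_j\|^2+a_j\|Rq_j-Vq_j\|^2-a_j\|k^\alpha Rq_j\|^2-a_j\rho\Big)\\
&\qquad\le\sum_j\Big(\frac{a_j}{1+a_j}\|Rq_j\|^2-a_j\|k^\alpha Rq_j\|^2\Big)\le\psi\,,
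\end{align*}
by \eqref{elem}. Extend the minimizer by zero on the orthogonal complement of $\cD'$. As $\cD'$ increases to $\cD$ and $\rho\to0$, this bounded net has a weak cluster point in the Hilbert--Schmidt class. By weak lower semicontinuity of norms, the cluster point is feasible and its squared norm is at most $\psi$.
\end{proof}

\subsection{Genericity of the condition ${\bf H}_3)$}

\begin{lemma}\label{Le.gen}
Condition ${\bf H}_3)$ holds on an open dense subset of $\{f\in H^\alpha(\cO):\min f>0\}$.
\end{lemma}

\begin{proof}
Openness follows from \eqref{conv}. For density we may start from a smooth $f$. Fix $x\in\cO$ and a vector $e\ne0$. Let $\phi=e\cdot\nabla_x{\cal G}(x,\cdot)$, where ${\cal G}$ is the Green function of \eqref{pde}. Up to sign, the derivative of $e\cdot\nabla u_f(x)$ in a direction $\theta\in C_c^\infty(\cO\setminus\{x\})$ is $\int\theta\,\nabla u_f\cdot\nabla\phi$.

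If this vanished for all $\theta$, then $\phi$ would be constant on the flow lines that avoid $x$. Since $\phi=0$ on $\partial\cO$ and $X_{u_f}$ covers almost all of $\cO$, we would get $\phi=0$ almost everywhere, which is false. So the derivative of $f\mapsto\nabla u_f(x)$ is onto. By compactness, one finite-dimensional space of directions $\theta$ makes $(\theta,x)\mapsto\nabla u_{f+\theta}(x)$ a submersion for small $\theta$ and $x$ near the critical set of $u_f$. By Sard's theorem, $u_{f+\theta}$ is a Morse function for almost all small $\theta$ in this space.
\end{proof}

\end{document}
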